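# The real Gopakumar–Vafa conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Walcher's real Gopakumar–Vafa conjecture for every closed real-oriented symplectic 6-manifold. In every Calabi–Yau class the real BPS numbers are integers and vanish in large genus. In conjugation-invariant classes they agree modulo 2 with the complex BPS numbers. We also prove, in all genera, that the real Gromov–Witten invariants of a smooth real quintic threefold do not depend on the quintic and satisfy Walcher's vanishing prediction. It follows that the ordinary Gopakumar–Vafa invariant $n_{d,g}$ of the quintic is even whenever $d\equiv g \pmod 2$.

## 1. Introduction

Let $(X,\omega)$ be a closed symplectic 6-manifold with an anti-symplectic involution $\phi$ and a real orientation in the sense of Georgieva and Zinger [GZ1, GZ2]. Every compact Kähler Calabi–Yau threefold with a real structure admits a real orientation [GZ3, §1.1]. Put
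$$\Gamma=\{A\in H_2(X;\mathbb Z): c_1(A)=0,\ \omega(A)>0\}.$$
For $A\in\Gamma$, let $\mathrm{GW}_{A,g}\in\mathbb Q$ be the ordinary Gromov–Witten invariant. Let $\mathrm{GW}^\phi_{A,g}\in\mathbb Q$ be the real invariant. It counts real stable maps from connected genus $g$ surfaces, with all topological types of involution.

The *BPS numbers* $n_{A,h}$ and the *real BPS numbers* $n^\phi_{A,h}$ are the rational numbers uniquely determined by
$$\sum_{A,g}\mathrm{GW}_{A,g}\,\lambda^{2g-2}q^A=\sum_{A,h}n_{A,h}\sum_{k\ge1}\frac1k\Big(2\sin\frac{k\lambda}2\Big)^{2h-2}q^{kA},\tag{1}$$
$$\sum_{A,g}\mathrm{GW}^\phi_{A,g}\,\lambda^{g-1}q^A=\sum_{A,h}n^\phi_{A,h}\sum_{k\ge1\text{ odd}}\frac1k\Big(2\sinh\frac{k\lambda}2\Big)^{h-1}q^{kA}.\tag{2}$$
The integrality of the $n^\phi_{A,h}$ was predicted by Walcher [Wa, §5], following work on orientifolds such as [BFM].

**Theorem A.**

1. Every $n^\phi_{A,h}$ is an integer.
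2. For each $E>0$, only finitely many $n^\phi_{A,h}$ with $\omega(A)\le E$ are nonzero.
3. If $\phi_*A=-A$, then $n^\phi_{A,h}\equiv n_{A,h}\pmod 2$.
4. If $A$ is primitive and $J$ is a generic real tame almost complex structure, then there are finitely many connected embedded real $J$-curves in class $A$. The number $n^\phi_{A,h}$ is a signed count of those of genus $h$.

In particular, the coefficient of $q^A$ in (2) is a rational function of $e^{\lambda/2}$.

Georgieva and Zinger give natural real orientations to three families of Calabi–Yau complete intersections in projective space with its standard conjugation [GZ3, §2.2]. Their multidegrees are $(5)$, $(3,3)$ and $(2,2,2,2)$. The topology of the real locus can change within a family, so deformation invariance does not compare all its members.

**Theorem B.** In each of these three families, all smooth real members have the same invariant $\mathrm{GW}^\phi_{d,g}$, for every degree $d\ge1$ and genus $g$. This invariant vanishes if $d\equiv g\pmod 2$. In multidegree $(2,2,2,2)$ it also vanishes if $g$ is even.

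**Corollary C.** For these threefolds the ordinary BPS number $n_{d,g}$ is even whenever $d\equiv g\pmod 2$. In multidegree $(2,2,2,2)$ it is also even whenever $g$ is even.

Theorem A also gives nonvanishing results. The genus one mirror formula [Zi] gives $n_{4,1}=3721431625$ for the quintic. Hence $\mathrm{GW}^\phi_{4,1}=n^\phi_{4,1}$ is an odd integer for every smooth real quintic.

### Previous results

For the complex formula (1), integrality is due to Ionel and Parker [IP], and finiteness to Doan, Ionel and Walpuski [DIW]. In the real case:

- Zamorzaev-Orleanschii proved integrality in genus zero [Za].
- Niu and Zinger treated classes with $c_1(A)>0$, where multiple covers do not contribute [NZ].
- Georgieva and Ionel proved the analogues of Theorem A(1)–(3) for the equivariant theory of a rank two bundle over a real curve [GI].

A sequel by Georgieva and Ionel on the compact case is announced in [GI] and [GZ4, §1]. I know of no available proof of that case.

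The independence statement in Theorem B was conjectured in [GZ3, §1.3], for a larger class of complete intersections. It is noted there to hold in genus zero, and shown to imply the vanishing predicted in [Wa].

### Method

We follow the cluster strategy of [IP], in the space of cycles as in [DIW]. Modulo curves of larger area, the contribution of an embedded curve is compared with that of a model. Three ingredients make this work for real curves.

- Along a generic path of real almost complex structures, the set of curves is zero-dimensional at every time (§3). We therefore never analyze real nodes or collisions of curves, although they occur in codimension one.
- A localization lemma (§4) reduces all wall-crossing to a single fold (§6), for the real and complex counts at once.
- Every embedded real curve with $c_1=0$ has a model that is both super-rigid and circle-invariant (§5). The circle action makes the real obstruction bundle complex, which identifies its Euler class with the integrand of [GI].

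## 2. Results used

Let $\mathcal J$ be the space of smooth $\omega$-tame almost complex structures with $\phi^*J=-J$. The Cayley transform based at a compatible element of $\mathcal J$ turns tameness into a pointwise convex condition. We use it to interpolate between elements of $\mathcal J$, also with invariant cutoff functions. A section or form is *real* if it is invariant under the relevant conjugation.

### 2.1 Virtual counts

As in [IP] and [DIW], we take the construction of virtual classes as given. In the real case they are oriented as in [GZ1] and [GZ2, §2.3]. We use three standard properties.

**(V1)** An open and closed subset of a moduli space of virtual dimension zero has a rational virtual count. The count is additive and depends only on the data near the images of the maps. It is constant along a compact open subset of a one-parameter moduli space.

**(V2)** Composing with $\phi$ and conjugating the domain preserves ordinary virtual counts. Indeed, this operation is antilinear on a deformation complex of index zero.

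**(V3)** Let $C$ be an embedded curve with normal Cauchy–Riemann operator $D$. Suppose that the stable maps $f$ onto $C$ form an open and closed subset of the moduli space, and that every $f^*D$ is injective. Then their count is the integral of the Euler class of $\mathrm{Ob}=\operatorname{coker}f^*D$ over the virtual class of maps to $C$. Orientations are related by
$$\det D_{f^*TX}=\det D_{f^*TC}\otimes\det f^*D.$$
In the real case all operators act on real sections.

### 2.2 Cycles

A *$J$-cycle* is a finite sum of irreducible $J$-curves with positive integer multiplicities. We use the following results of [DIW, §2.1]. Neither requires a genus bound.

**(C1)** Let $J_n\to J$, and let $Z_n$ be $J_n$-cycles of bounded area. A subsequence converges to a $J$-cycle, both as currents and in the Hausdorff distance of supports.

**(C2)** If the limit is an embedded curve of multiplicity one, then the cycles in the subsequence are eventually embedded of multiplicity one, and they converge in $C^1$. By elliptic regularity they converge smoothly.

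### 2.3 Local curves

Let $C$ be a connected curve of genus $g$, and let $L,L'$ be line bundles of degree $g-1$.

**(L1)** The connected equivariant Gromov–Witten series of $L\oplus L'$, for the circle action with weights $(1,-1)$, is
$$G_g(\lambda,q)=\log\sum_{\rho}q^{|\rho|}\prod_{\square\in\rho}\Big(2\sin\frac{h(\square)\lambda}{2}\Big)^{2g-2}.$$
Here $\rho$ runs over partitions and $h(\square)$ is the hook length [BP, §7]. The BPS numbers of $G_g$ are integers [IP, Proposition 3.4].

Now let $c$ be an anti-holomorphic involution of $C$, and give $L\oplus c^*\overline L$ the conjugation that swaps the summands. A real trivialization of $TC\oplus L\oplus c^*\overline L$ determines *twisted orientation data* in the sense of [GI]. These data orient the spaces $\overline{\mathfrak M}_h(C,d)^c$ of connected real maps to $C$. Put
$$R_g(\lambda,q)=\sum_{d\ge1,\,h\ge0}\lambda^{h-1}q^d\int_{[\overline{\mathfrak M}_h(C,d)^c]^{\rm vir}}c_{h-1-d(g-1)}\big(-\operatorname{Ind}\bar\partial_L\big).$$

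**(L2)** The series $R_g$ depends on $c$ and on the orientation data only through $q\mapsto\pm q$. Its coefficient of $q$ is $\pm(2\sinh\frac\lambda2)^{g-1}$. Its real BPS numbers are integers, vanish for large $h$ in each degree, and agree modulo 2 with the BPS numbers of $G_g$. See [GI, §1 and Theorem 10.1].

Since $k$ is odd in (2), the substitution $q\mapsto-q$ changes real BPS numbers only by signs.

## 3. Transversality

Fix $E>0$. Let $\mathcal K$ be the compact space of nonempty closed subsets of $X$, with a $\phi$-invariant Hausdorff metric. Define
$$\mathcal S(J)=\{\text{supports of connected $J$-cycles with $c_1=0$ and area}\le E\}\subset\mathcal K.$$
By (C1), the set $\mathcal S=\{(J,K):K\in\mathcal S(J)\}$ is closed in $\mathcal J\times\mathcal K$. Call $J$ *thin* if the compact space $\mathcal S(J)$ is zero-dimensional, meaning that it has a basis of clopen sets.

A *simple real curve* is a real $J$-holomorphic map $u:(\Sigma,\sigma)\to(X,\phi)$ that is an embedding off a finite set. Here $\Sigma$ is smooth and closed, but may be disconnected. Any finite union of irreducible curves, together with its conjugate, is the image of such a map.

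The expected dimension at $u$ is $c_1(u_*[\Sigma])$. It is even, because a real orientation includes a square root of $\det TX$. An embedded real curve with $c_1=0$ is *regular* if its normal operator is invertible on real sections.

**Proposition 3.1.** There is a dense set of $J\in\mathcal J$, called *generic*, with the following properties.

(a) For generic $J$, no simple real curve has $c_1<0$, and those with $c_1=0$ are embedded and regular. Thus $\mathcal S(J)$ is a countable set of embedded curves.

(b) Any path in $\mathcal J$ with generic endpoints can be approximated, relative to its endpoints, by a path of thin structures.

*Proof.* **The universal moduli space.** Let $\Sigma^\circ\subset\Sigma$ be the complement of the critical and multiple points of a simple real curve $u$. Every real $u^*TX$-valued $(0,1)$-form with compact support in $\Sigma^\circ$ equals $\frac12Y\circ du\circ j$ for some $Y\in T_J\mathcal J$. To find $Y$, define it along the image, extend it to $X$, and average under $\phi$. These forms are dense in $L^p$, so the universal linearization
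$$(\xi,Y)\longmapsto D_u\xi+\tfrac12Y\circ du\circ j$$
is onto.

Let $P\subset\Sigma$ be finite and invariant, and let $\xi$ be a real solution of $D_u\xi=0$ near $P$. Cut $\xi$ off in annuli contained in $\Sigma^\circ$, and cancel the error by a suitable $Y$. This gives a tangent vector to the universal moduli space that agrees with $\xi$ near $P$.

Local solutions exist with any given value at a point. They also exist with value zero and any given complex-linear derivative. Both facts hold because, after rescaling, $D_u$ is a small perturbation of $\bar\partial$. Averaging gives real solutions with any real such data.

Thus evaluation at distinct, pairwise nonconjugate points is a submersion, with target $X^\phi$ at a real point and $X$ at any other point. The condition $du(z)=0$ is also cut out transversally. We may now apply the Sard–Smale theorem in Floer spaces of smooth perturbations, as in [MS, Chapter 3].

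**Proof of (a).** The following conditions change the dimension by the amounts shown.

| Condition | Change |
|---|---|
| A nonreal point maps to $X^\phi$ | $2-3$ |
| Two real points have the same image | $2-3$ |
| Two nonreal, nonconjugate points have the same image | $4-6$ |
| $du=0$ at a real point | $1-3$ |
| $du=0$ at a nonreal point | $2-6$ |

These cover every failure to be an embedding, which proves (a). Since $\Sigma$ may be disconnected, this includes the disjointness of distinct irreducible curves with $c_1=0$. A countable compact metric space is zero-dimensional, so generic structures are thin.

**Proof of (b).** Take a countable atlas of $X$. In each chart, consider the 3-planes obtained by setting three coordinates equal to rational numbers. Call this countable collection $\mathcal P$. Every embedded 3-disc in $X$ meets a member of $\mathcal P$, because its projection to some three coordinates has image with interior.

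A generic path $J_t$ has the following properties over $0<t<1$.

- No simple real curve has $c_1<0$, since then $c_1\le-2$.
- Every simple real curve with $c_1=0$ is immersed.
- The pairs $(t,C)$, with $C$ an irreducible $J_t$-curve and $c_1(C)=0$, are parametrized by a second countable 1-manifold $M$. Here we take the disjoint union of the moduli spaces of real and of nonreal curves.
- No simple real curve with $c_1=0$ sends two distinct nonreal, nonconjugate points into members of $\mathcal P$. The dimension of this problem is $1+4-6<0$.

We claim that each fibre $M_t$ is totally disconnected. Otherwise it contains an open interval of $M$. The curves are immersed, so a nonzero tangent vector to this interval has a nonzero normal component. Hence the nonreal points of the curves in any subinterval sweep out a set containing an embedded 3-disc.

Some curve $C_1$ in the interval therefore meets a member of $\mathcal P$ at a nonreal point. So does a curve $C_2$ in a subinterval that omits $C_1$ and $\phi C_1$. The union of $C_1$, $C_2$ and their conjugates contradicts the last property above. This proves the claim.

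Every $K\in\mathcal S(J_t)$ is a finite union of members of $M_t$. Choose a countable basis of compact neighbourhoods in $M_t$. For pairwise disjoint members $B_1,\dots,B_r$ of this basis, taking the union of curves defines a continuous injection $B_1\times\dots\times B_r\to\mathcal K$. Its image is compact and zero-dimensional. These countably many images cover $\mathcal S(J_t)$. By the countable sum theorem [HW, Chapter II], $\mathcal S(J_t)$ is zero-dimensional. ∎

## 4. Local counts

For $0<b\le E$, let $\mathcal R_b(J)$ be the set of $K\in\mathcal S(J)$ such that $\phi K=K$ and the area of $K$ is at most $b$. Here each component of $K$ is counted once. By (C1), these sets form a closed subset $\mathcal R_b\subset\mathcal S$.

Let $\mathcal Y$ be $\mathcal S$ or $\mathcal R_b$. Since $\mathcal K$ is compact, we have:

> (∗) If a closed subset of $\mathcal K$ misses $\mathcal Y(J)$, then it misses $\mathcal Y(J')$ for all $J'$ near $J$.

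An invariant open set $U\subset\mathcal K$ is *admissible for $\mathcal Y$ at $J$* if $\partial U\cap\mathcal Y(J)=\emptyset$. This is an open condition on $J$. Every invariant clopen subset of $\mathcal Y(J)$ has the form $U\cap\mathcal Y(J)$ with $U$ admissible: take a small metric neighbourhood of it.

**Definition.** A *local count* on $\mathcal Y$ assigns an element $I(J,S)$ of a fixed abelian group to each $J\in\mathcal J$ and each invariant clopen $S\subset\mathcal Y(J)$. It must be additive in $S$. The function $J\mapsto I(J,U\cap\mathcal Y(J))$ must be locally constant wherever $U$ is admissible.

The image of a stable map depends continuously on the map. So by (V1), the virtual count of real or ordinary stable maps with image in $S$ is a local count on $\mathcal S$. This holds in each genus and each class $A\in\Gamma$ with $\omega(A)\le E$.

**Lemma 4.1 (Localization).** Let $I$ be a local count on $\mathcal S$ such that $I(J,S)=0$ whenever $S\cap\mathcal R_b(J)=\emptyset$. Then there is a local count $I_b$ on $\mathcal R_b$ with
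$$I(J,S)=I_b\big(J,S\cap\mathcal R_b(J)\big).$$

*Proof.* Suppose that $U$ and $V$ are admissible for $\mathcal R_b$ at $J$ and have the same intersection with $\mathcal R_b(J)$. Then they have the same intersection with $\mathcal R_b(J')$ for all nearby $J'$. This follows by applying (∗) to $(\overline U\setminus V)\cup(\overline V\setminus U)$. We call this property *persistence*.

First let $J$ be thin, and let $T\subset\mathcal R_b(J)$ be clopen. There is a clopen $S\subset\mathcal S(J)$ with $S\cap\mathcal R_b(J)=T$. Replacing $S$ by $S\cap\phi S$ makes it invariant. Put $I_b(J,T)=I(J,S)$. Two choices of $S$ differ by invariant clopen sets that miss $\mathcal R_b(J)$. So $I_b(J,T)$ is well defined and additive in $T$.

Fix $U$, and let $\mathcal J_U$ be the open set where $U$ is admissible for $\mathcal R_b$. At a thin $J\in\mathcal J_U$, write the set $S$ chosen for $T=U\cap\mathcal R_b(J)$ as $V\cap\mathcal S(J)$, with $V$ admissible for $\mathcal S$. Persistence shows that $I_b(J,U\cap\mathcal R_b(J))$ is locally constant on the thin structures in $\mathcal J_U$. It is therefore constant along paths of thin structures in $\mathcal J_U$.

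By Proposition 3.1(b), this function takes a single value on the generic points of each path component of $\mathcal J_U$. Use that value to define $I_b(J,U\cap\mathcal R_b(J))$ on the whole component. By persistence, the result depends only on $J$ and $U\cap\mathcal R_b(J)$. Additivity and the displayed identity follow by passing to a nearby generic structure. ∎

## 5. The model around a real curve

Let $C$ be a connected embedded real $J$-curve of genus $g$, with $c_1(C)=0$ and $\omega(C)\le E$. Let $c=\phi|_C$, and let $N$ be the normal bundle. Identify a neighbourhood of $C$ equivariantly with a disc bundle in $\pi:N\to C$, by a map whose derivative along $C$ is complex-linear.

### 5.1 The normal bundle

Bundles with conjugation over $(C,c)$ are classified by their rank, their degree, and $w_1$ of their real part [BHH, §4]. The bundle $N$ has degree $2g-2$. Its real part is orientable, since $X^\phi$ is. So for a line bundle $L$ of degree $g-1$ there are real isomorphisms
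$$N\cong L\oplus c^*\overline L,\qquad L\otimes c^*\overline L\cong K_C.$$
Choose a holomorphic structure on $L$. The induced $\bar\partial$-operator on $K_C$ differs from the standard one by a real $(0,1)$-form $\alpha$. Subtracting $\alpha/2$ from $\bar\partial_L$ makes the second isomorphism holomorphic.

We obtain a real, holomorphic, nondegenerate symmetric form
$$\beta:N\otimes N\to K_C,\qquad \beta\big((v_1,v_2),(w_1,w_2)\big)=v_1\otimes w_2+w_1\otimes v_2.$$
The circle acts on $N$ with weights $(1,-1)$. This action preserves $\beta$ and commutes with the conjugation. A metric on $L$ gives a Hermitian metric $\langle\cdot,\cdot\rangle$ on $N$, linear in the first variable and compatible with both symmetries.

### 5.2 Almost complex structures from equations

Let $J_N$ be the complex structure on the total space of $N$. For a real section $F$ of $\pi^*(\Lambda^{0,1}T^*C\otimes N)$, put
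$$J_F=J_N+2iF\circ d\pi.$$
This is a real almost complex structure. A map into $N$ is a pair $(f,s)$, with $f$ a map to $C$ and $s$ a section of $f^*N$. It is $J_F$-holomorphic exactly when $f$ is holomorphic and
$$\bar\partial s+F(s)\circ df=0.\tag{3}$$

If $F$ vanishes on the zero section, then $J_F=J$ on $TX|_C$, so $J_F$ is tame near $C$. Interpolating with $J$ gives an element of $\mathcal J$ that equals $J_F$ near $C$. We also call it $J_F$. This works continuously, on a fixed neighbourhood of $C$, for compact families of such $F$ and for their small perturbations.

### 5.3 The model and its counts

Choose an area form $\mu$ on $C$ with $c^*\mu=-\mu$. Define an antilinear map $B:N\to\Lambda^{0,1}T^*C\otimes N$ by
$$\beta(Bv,w)=i\langle w,v\rangle\,\mu.$$
The form $i\mu$ is fixed by the conjugation $\alpha\mapsto\overline{c^*\alpha}$, so $B$ is real. It commutes with the circle action, because $\beta$ and the metric are invariant.

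Let $J_C=J_F$ for $F(v)=Bv$. Its normal operator along $C$ is $D_C=\bar\partial+B$. The vanishing argument below goes back to Lee and Parker [LP] and is used in [IP].

**Proposition 5.1.** The curve $C$ is regular for $J_C$ and isolated in $\mathcal S(J_C)$. The ordinary and real stable maps with image $C$ contribute $G_g(\lambda,q^{[C]})$ and $R_g(\lambda,\pm q^{[C]})$ respectively.

*Proof.* **Rigidity.** Let $f:\Sigma\to C$ be a nonconstant holomorphic map from a smooth connected closed surface, and suppose $(f^*D_C)s=0$. The $(1,0)$-form $\theta=\beta(s,s)\circ df$ satisfies
$$d\theta=-2i|s|^2f^*\mu.$$
Stokes' theorem gives $s=0$.

On a contracted component of a stable map, a solution $s$ is constant. Hence $f^*D_C$ is injective for every connected stable map $f$ of positive degree. By (3), every nonconstant connected stable map near $C$ has image $C$. So $C$ is regular and isolated, and (V3) applies.

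**The ordinary count.** The operators $f^*(\bar\partial+\tau B)$, for $0\le\tau\le1$, form a circle-equivariant homotopy of Fredholm families. So the equivariant Euler class of $\mathrm{Ob}$, with its standard orientation, is that of $-\operatorname{Ind}\bar\partial_N$. The rank of $\mathrm{Ob}$ equals the virtual dimension of the space of maps to $C$. The equivariant and ordinary integrals therefore agree, and (L1) gives $G_g$.

**The real obstruction bundle.** For a real map $f$, projection to the first summand identifies real sections of $f^*N$ with all sections of $f^*L$. The same holds for $(0,1)$-forms. Under this identification the circle acts by scalar multiplication.

The operators $f^*(\bar\partial+\tau B)$ on real sections are therefore *complex-linear*. At $\tau=0$ they equal $\bar\partial_{f^*L}$. Thus $\mathrm{Ob}$ is a complex orbibundle with K-theory class $-\operatorname{Ind}\bar\partial_L$. For its complex orientation, in genus $h$ and degree $d$,
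$$e(\mathrm{Ob})=c_{h-1-d(g-1)}(-\operatorname{Ind}\bar\partial_L).\tag{4}$$

**Orientations.** Write $\delta$ for the determinant line of $\bar\partial$ on real functions on the domain of $f$. The real orientation of $X$ provides a line bundle $\Theta$ with conjugation, dual to a square root of $\det TX$. It also provides a homotopy class of real trivializations
$$\Psi:TX|_C\oplus2\Theta|_C\to\underline{\mathbb C}^{5}.$$
By [GZ2, §2.3], the line $\det D_{f^*TX}\otimes\delta^{\otimes3}$ is oriented using $f^*\Psi$ and the canonical orientations of the squares $(\det D_{f^*\Theta})^{\otimes2}$ and $\delta^{\otimes2}$.

We first remove $\Theta$. There is a real isomorphism
$$2\Theta|_C\cong\Theta|_C\oplus c^*\overline{\Theta|_C},\qquad (v,w)\mapsto\big(v+iw,\ \tilde\phi(v-iw)\big),$$
where $\tilde\phi$ is the conjugation of $\Theta$. Since $\Theta|_C$ has degree zero, it is trivial as a complex line bundle. A complex trivialization thus gives a real isomorphism $2\Theta|_C\cong2\underline{\mathbb C}$.

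After pullback by any $f$, this isomorphism preserves the complex orientations of determinants obtained by projection to the first summand. On each side, the complex orientation differs from the square orientation by $(-1)^{m(m-1)/2}$, where $m=1-h$ is the index [GZ4, Lemma 3.1]. So the isomorphism also preserves the square orientations.

We may therefore replace $\Psi$ by a real trivialization of $TX|_C\oplus\underline{\mathbb C}^2$. Real trivializations are classified up to homotopy by their determinants and spin structures [GZ2, §2.3]. So this one is the stabilization of a real trivialization $\Psi'$ of
$$TX|_C=TC\oplus L\oplus c^*\overline L.$$

Use $\Psi'$ as twisted orientation data on $C$. The procedure of [GI] orients $\det D_{f^*TC}\otimes\delta$ using $f^*\Psi'$, the complex orientation of $\det\bar\partial_{f^*L}$, and the square orientation of $\delta^{\otimes2}$. Both procedures then use the orientation of [GZ1] on $\delta$ tensored with the determinant of the real Deligne–Mumford space.

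Consequently the orientation of $\mathrm{Ob}$ in (V3) is the complex one. Equation (4) and (L2) finish the proof. ∎

## 6. Comparison with the model

Let $I_b$ be any local count on $\mathcal R_b$. In this section $C$ is as in §5, with
$$b/2<\omega(C)\le b.$$

**Lemma 6.1.** Suppose $(J_n,K_n)\to(J,C)$ in $\mathcal R_b$. Then for large $n$ the set $K_n$ is the graph of a real section of $N$, and these sections converge smoothly to zero.

*Proof.* Give each component of $K_n$ multiplicity one. By (C1), every subsequence has a further subsequence converging to a cycle $mC$ of area at most $b$. This forces $m=1$. Now apply (C2). ∎

Suppose $C$ is regular. By Lemma 6.1 and the implicit function theorem, a small neighbourhood of $C$ in $\mathcal K$ contains exactly one element of $\mathcal R_b(J')$ for each $J'$ near $J$. So $I_b(J,\{C\})$ is defined, and it is constant along paths of regular pairs $(J,C)$.

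**Proposition 6.2.** If $C$ is regular for $J$, then $I_b(J,\{C\})=\pm I_b(J_C,\{C\})$.

*Proof.* **Step 1: dependence on the normal operator.** Consider the $J'\in\mathcal J$ that agree with $J$ on $TX|_C$. In Cayley coordinates they form a convex set. The normal operator is an affine function on this set, since it depends affinely on the first derivative of $J'$ along $C$.

Let $\mathcal D$ be the affine space of real-linear Cauchy–Riemann operators on $N$ that commute with the conjugation. They have index zero on real sections. By §5.2 with $F$ linear, every path in $\mathcal D$ comes from a path of structures $J'$.

So if the normal operator $D$ of $J'$ is invertible, then $I_b(J',\{C\})$ depends only on $D$. Call it $\iota(D)$. It is constant along paths of invertible operators.

**Step 2: a generic path of operators.** Let $D\in\mathcal D$ have an $r$-dimensional kernel, with $r\ge1$. Fix a nonzero $\xi\in\ker D$. For a nonzero real form $\eta$ orthogonal to the image of $D$, the perturbation $a(v)=\operatorname{Re}\langle v,\xi\rangle\,\eta$ is real. By unique continuation,
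$$(a\xi,\eta)_{L^2}=\int_C|\xi|^2|\eta|^2\mu>0.\tag{5}$$
Thus $a\mapsto[a\xi]$ maps onto $\operatorname{coker}D$.

By the usual finite-dimensional reduction, the locus of corank $r$ lies locally in a submanifold of codimension $r$, and the locus of corank one is a hypersurface. We can therefore join the normal operator of $J$ to $D_C$ by a smooth path that is invertible except at finitely many times. At those times its kernel is one-dimensional.

**Step 3: one crossing.** Let $D_t$ be such a crossing, at $t=0$. Let $\xi$ and $\eta$ span the kernel and cokernel of $D_0$. By §5.2 there are structures $J_{t,\varepsilon}\in\mathcal J$ whose holomorphic graphs near $C$ are the solutions of
$$D_ts+(|s|^2-\varepsilon)\,\eta=0.\tag{6}$$
The map $(w,\varepsilon)\mapsto D_0w-\varepsilon\eta$ is an isomorphism on $\xi^\perp\oplus\mathbb R$. So the small real solutions of (6) form a surface
$$s=x\xi+w(t,x),\qquad \varepsilon=\kappa(t,x),$$
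with $w(t,0)=0$ and $\kappa(t,0)=0$. A solution is regular exactly when $\kappa_x\ne0$.

Differentiating (6) once at the origin gives $w_x=0$ and $\kappa_x=0$ there. Differentiating twice, pairing with $\eta$, and using (5) gives
$$\kappa_{xx}(0,0)\,\|\eta\|_{L^2}^2=2\int_C|\xi|^2|\eta|^2\mu>0.$$
In a suitable small box, the regular solutions therefore form two connected sets, $\{\kappa_x>0\}$ and $\{\kappa_x<0\}$. The count $I_b$ of a single solution takes constant values $\iota_+$ and $\iota_-$ on these sets.

Now fix $t=0$. By Lemma 6.1, the curve $C$ is isolated in $\mathcal R_b(J_{0,0})$. Take a small admissible neighbourhood $U$ of $C$. For small $\varepsilon<0$, the set $U\cap\mathcal R_b(J_{0,\varepsilon})$ is empty. For small $\varepsilon>0$, it consists of one solution from each of the two sets. Local constancy gives $\iota_++\iota_-=0$.

For $t\ne0$ the solution $x=0$ is regular, so $\iota(D_t)=\pm\iota_+$. Thus each crossing changes $\iota$ by at most a sign. ∎

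## 7. Proof of Theorem A

We need the local form of the Ionel–Parker theorem.

**(IP)** For any clopen $S\subset\mathcal S(J)$, invariant or not, the ordinary counts of maps with image in $S$ have integer BPS numbers in all classes of area at most $E$.

This is the conclusion of the cluster argument of [IP] and [DIW]. Remark 7.1 explains how it also follows from the present argument.

Let $\mathbb V$ be the group of pairs of series with rational coefficients, shaped like the left sides of (2) and (1), and truncated to $\omega(A)\le E$. Each pair has real and ordinary BPS numbers $n^\phi_{A,h}$ and $n_{A,h}$. Let $\mathbb L\subset\mathbb V$ be the subgroup defined by two conditions:

- the $n^\phi_{A,h}$ are integers, and all but finitely many are zero;
- $n^\phi_{A,h}-n_{A,h}\in2\mathbb Z$ whenever $\phi_*A=-A$.

Let $I(J,S)\in\mathbb V/\mathbb L$ be the class of the pair of real and ordinary counts of maps with image in $S$. This is a local count on $\mathcal S$. Parts (1)–(3) of Theorem A say that $I(J,\mathcal S(J))=0$ for every $E$. Consider the following statement.

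> $P(b)$: for every $J$ and every invariant clopen $S\subset\mathcal S(J)$ that misses $\mathcal R_b(J)$, we have $I(J,S)=0$.

By (∗) and local constancy, it suffices to check $P(b)$ for generic $J$.

**$P(E)$ holds.** Here $\phi$ acts freely on $S$, so no real map from a connected domain has image in $S$. Since $S$ is compact and zero-dimensional, we can write $S=S'\sqcup\phi S'$ with $S'$ clopen. By (V2),
$$n_{A,h}(S)=n_{A,h}(S')+n_{-\phi_*A,h}(S').$$
If $\phi_*A=-A$, this is an even integer by (IP). So $I(J,S)=0$.

**$P(b)$ implies $P(b/2)$.** By $P(b)$, Lemma 4.1 gives a local count $I_b$. Let $J$ be generic, and let $S$ miss $\mathcal R_{b/2}(J)$.

The compact set $T=S\cap\mathcal R_b(J)$ consists of regular embedded real curves with area in $(b/2,b]$. Each is isolated in $T$ by §6, so $T$ is finite. Proposition 6.2 gives
$$I(J,S)=\sum_{C\in T}I_b(J,\{C\})=\sum_{C\in T}\pm I_b(J_C,\{C\})=\sum_{C\in T}\pm I(J_C,\{C\}).$$
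The last equality holds because $\{C\}$ is clopen in $\mathcal S(J_C)$. Each term on the right is zero, by Proposition 5.1 and (L2).

**Conclusion.** We have proved $P(E/2^k)$ for all $k$. For fixed $J$, nonconstant curves have area bounded away from zero, so $\mathcal R_b(J)$ is empty for small $b$. Hence $I(J,\mathcal S(J))=0$. This proves parts (1)–(3).

**Primitive classes.** Let $A$ be primitive and take $E=\omega(A)$. Now let $I$ be the coefficient of $q^A$ in the real count, with values in $\mathbb Q((\lambda))$. Lemma 4.1 applies with $b=E$.

For generic $J$, every real stable map in class $A$ has as its image an embedded real curve in class $A$. Let $T$ be the set of these curves. A limit of members of $T$ is a cycle $mC$ with $C$ embedded. Projecting a tubular neighbourhood onto $C$ and comparing areas gives $A=m[C]$, so $m=1$.

Thus $T$ is compact. Its points are isolated in $\mathcal R_E(J)$, so it is finite and clopen. Choose an invariant clopen $S\subset\mathcal S(J)$ with $S\cap\mathcal R_E(J)=T$. It contains the image of every real map in class $A$. Propositions 6.2 and 5.1 then give
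$$\sum_g\mathrm{GW}^\phi_{A,g}\lambda^{g-1}=I_E(J,T)=\sum_{C\in T}\pm\Big(2\sinh\frac\lambda2\Big)^{g(C)-1}.$$
Comparison with (2) proves part (4). ∎

**Remark 7.1.** To obtain (IP), repeat §§3–7 without the involution. Use all tame structures, all curves and all sections, and replace $c^*\overline L$ by $K_C\otimes L^{-1}$. Keep only the ordinary count, and let $\mathbb L$ consist of the series with integer BPS numbers. Then $\mathcal R_E=\mathcal S$, so $P(E)$ is trivial and (IP) is not used. The inductive step needs only (L1).

## 8. Complete intersections

Fix one of the three multidegrees $(a_1,\dots,a_r)$ of Theorem B, and let $\mathbb P=\mathbb P^{r+3}$. For a tuple $F=(F_1,\dots,F_r)$ of real forms of these degrees, let $X_F\subset\mathbb P$ be its zero scheme. On the locus where $dF$ is surjective, the Euler sequence and $dF$ give a homotopy class of real isomorphisms
$$TX_F\oplus\mathcal O\oplus\bigoplus_i\mathcal O(a_i)\cong\mathcal O(1)^{\oplus(r+4)}.\tag{7}$$
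The real orientation of [GZ3, §2.2] is induced through (7) by fixed data on $\mathbb P$. It is therefore defined on this locus for every $F$, and it varies continuously with $F$.

**Lemma 8.1.** Let $X_t=X_{F_t}$ come from a smooth path of real tuples. Suppose that $X_t$ is a smooth threefold for $t\ne0$, and that the only singularity of $X_0$ is an ordinary double point $p$. Then $\mathrm{GW}^\phi_{d,g}(X_t)$ is the same for $t>0$ and $t<0$.

*Proof.* The point $p$ is real, since it is unique. Let $\widetilde X\to X_0$ be the blow-up at $p$, with exceptional quadric $Q$. It is a smooth real threefold. The canonical bundle of $X_0$ is trivial, so $c_1(\widetilde X)=-[Q]$.

Fix a small invariant closed ball $W\subset\mathbb P$ around $p$. Perturb the complex structure of $X_0$ outside $W$ to a generic real tame structure $J$. It lifts to $\widetilde X$.

Consider simple real curves in $\widetilde X$ all of whose components leave the preimage of $W$. The transversality argument of §3 applies to them. Indeed, a form annihilating the image of the universal linearization vanishes on an open subset of each component, and hence everywhere by unique continuation. So for generic $J$ no such curve has $c_1<0$.

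Suppose an irreducible $J$-curve in $X_0$ passed through $p$. It cannot lie in $W$, where $\omega$ is exact. Since $J$ is standard near $p$, the curve has a proper transform in $\widetilde X$. This transform meets $Q$ positively, so it has $c_1<0$. Its union with its conjugate contradicts the previous paragraph. Thus no $J$-curve passes through $p$.

Away from $p$, the $X_t$ form a smooth family of symplectic submanifolds. Extend $J$ to a smooth family of real tame structures $J_t$ on $\mathbb P$ that are standard near $p$ and preserve $TX_t$.

Fix $d$ and $g$, and apply Gromov compactness in $\mathbb P$. For small $|t|$, every stable $J_t$-map to $X_t$ of degree $d$ and genus $g$ avoids a fixed neighbourhood of $p$. Otherwise a limit would contain a $J$-curve in $X_0$ through $p$.

The parametrized moduli space over a small closed interval is therefore compact. Its maps lie in the region where the family is smooth and continuously real-oriented. Property (V1) proves the lemma. ∎

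*Proof of Theorem B.* In each of the three families the degrees $a_i$ are equal. So $F$ defines a hyperplane section $\sum y_iF_i(x)=0$ of $\mathbb P^{r-1}\times\mathbb P$, embedded by $\mathcal O(1,a_1)$. This section is smooth exactly when $X_F$ is a smooth threefold. If it has a single ordinary double point, then so does $X_F$.

By the theory of Lefschetz pencils, all other tuples lie in a subvariety of complex codimension at least two. Its real points have real codimension at least two. Any two smooth real members can therefore be joined by a path with only finitely many singular members, each as in Lemma 8.1. This proves that $\mathrm{GW}^\phi_{d,g}(X_F)$ is independent of $F$.

Changing the real coordinates or the order of the equations amounts to changing $F$. The hypothesis of [GZ3, Theorem 1.6(2)] is thus satisfied. That theorem says that the invariants then vanish if $d-g$ is even, or if $g$ and some $a_i$ are even. These are the stated vanishing results. ∎

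For the quintic the last step can be seen directly. Replacing $F$ by $-F$ changes (7) by $-1$ on $\mathcal O(5)$. This multiplies the orientation of the moduli space by $(-1)^{5d+1-g}$, since the exponent is the index on the pullback of $\mathcal O(5)$. So when $d\equiv g\pmod2$, the invariant equals its own negative.

*Proof of Corollary C.* Since $k$ is odd, the transformation (2) preserves the parities of both degree and genus. So $n^\phi_{d,g}=0$ in each parity class where Theorem B gives vanishing. Here $H_2(X;\mathbb Z)=\mathbb Z$ and $\phi_*=-1$, so Theorem A(3) shows that $n_{d,g}$ is even. ∎
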